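# Convex sets in hyperbolic 3-space are determined by their boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an intrinsic isometry between the boundaries of two three-dimensional convex sets in $\mathbb H^3$ is a congruence if and only if it extends conformally, in a weak sense, to their ideal boundaries. No compactness, smoothness or group action is assumed. We deduce uniqueness in the Weyl problem for unbounded convex sets, and the universal form of Thurston's conjecture on induced metrics. We also show that compact hyperbolic 3-manifolds with arbitrary convex boundary are determined by the boundary metric, and we prove an Ahlfors–Beurling rigidity theorem for convex surfaces. The proof is a fixed point count.

## 1. Introduction

Luo [Lu] proves global rigidity of finite polyhedral surfaces by means of convex functionals. Such results are closely tied to the rigidity of hyperbolic polyhedra [Ri, BPS]. For infinite surfaces there is no functional to minimize, and one is led to the following question [LSW, LW]: *when is a convex subset of $\mathbb H^3$ determined by the intrinsic geometry of its boundary?*

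A **body** is a closed convex set $K\subsetneq\mathbb H^3$ with nonempty interior. Let $\overline K$ be its closure in the closed Poincaré ball $\overline{\mathbb B}$, and put
$$S=\partial K\subset\mathbb H^3,\qquad \Lambda=\overline K\cap\mathbb S^2,\qquad \Sigma=S\cup\Lambda .$$
The set $\Sigma$ is a topological sphere, while $S$ may be disconnected. For two bodies $K_1,K_2$, an **isometry** $f:S_1\to S_2$ is a homeomorphism preserving the lengths of curves. It is a **congruence** if it is the restriction of an isometry of $\mathbb H^3$ carrying $K_1$ to $K_2$.

Some condition at infinity is needed. As Thurston showed, the convex hull of any non-round Jordan curve is bounded by two copies of $\mathbb H^2$.

### Previous results

- **Compact bodies and ideal polyhedra** are rigid, by Pogorelov and Milka [Po, Mi] and by Rivin [Ri].
- **Small or round ideal boundary.** Luo, Luo and Rao [LLR] treat the case where both $\Lambda_i$ have zero length. Zhao [Z] allows finitely many round discs in addition, and also sets with countably many components that are all discs or points.
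- **Compact manifolds with convex boundary.** Schlenker [S1] proved uniqueness for smooth strictly convex boundary. Prosanov treated Fuchsian manifolds [P1] and generic polyhedral metrics [P2]. Dular and Schlenker [DS] recently proved Thurston's conjecture that a convex cocompact manifold is determined by the metric on the boundary of its convex core.
- **Unbounded bodies without symmetry.** Bonsante, Danciger, Maloni and Schlenker [BDMS] and Schlenker [S2] proved existence theorems and left uniqueness open.

### New results

A map $f:\Sigma_1\to\Sigma_2$ is **conformal at** $\xi\in\Lambda_1$ if there is an isometry $m$ of $\mathbb H^3$ with $m(\xi)=f(\xi)$ and $|f(x)-m(x)|=o(|x-\xi|)$ as $x\to\xi$ in $\Sigma_1$. Here $|\cdot|$ is the Euclidean norm. We write $\mathcal H^k$ for Hausdorff measure.

**Theorem 1.** *An isometry $f:S_1\to S_2$ is a congruence if and only if it extends to a homeomorphism $\Sigma_1\to\Sigma_2$ with the following property.*

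**(C)** *There is a set $E\subset\Lambda_1$ such that $f$ is conformal at every point of $\Lambda_1\setminus E$, and $\mathcal H^2\{(\xi,f(\xi)):\xi\in E\}=0$.*

The choice $E=\Lambda_1$ is allowed, and suffices for several applications.

**The Weyl problem.** Let $U\subset\widehat{\mathbb C}$ be a nonempty open set with a conformal metric $h=\lambda^2|dz|^2$. The metric may be smooth, or an Alexandrov metric in Reshetnyak's isothermal form [Re]. Following [S2], a **realization** of $(U,h)$ is a body together with a homeomorphism $\varphi:\widehat{\mathbb C}\to\Sigma$ that maps $(U,h)$ isometrically onto $S$ and is conformal on $\widehat{\mathbb C}\setminus\overline U$. Schlenker asks whether realizations exist and are unique.

Call a realization **regular** if $\varphi\in W^{1,2}(\widehat{\mathbb C},\mathbb R^3)$ and $D\varphi$ is a nonzero conformal linear map at almost every point of $\partial U$. Call a compact set $X$ **removable** if it has zero area and every continuous function on $\widehat{\mathbb C}$ that lies in $W^{1,2}(\widehat{\mathbb C}\setminus X)$ lies in $W^{1,2}(\widehat{\mathbb C})$. Sets of $\sigma$-finite length, quasicircles and boundaries of John domains are removable; see [JS].

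**Theorem 2.** *Any two regular realizations of $(U,h)$ are congruent, in the sense that $\varphi_2\varphi_1^{-1}:S_1\to S_2$ is a congruence. If $\partial U$ is removable, every realization is regular.*

**Quasicircles.** Fix $\kappa\in[-1,0)$, and let $J$ be a quasicircle passing through $0,1,\infty$ in this order. It spans two surfaces $S^\pm$ of constant curvature $\kappa$ that bound a convex set. For $\kappa=-1$ this set is the convex hull of $J$. Give the upper and lower half-planes their complete conformal metrics of curvature $\kappa$, and let $V^\pm$ be orientation-preserving isometries from them onto $S^\pm$.

By [BDMS], the maps $V^\pm$ extend to homeomorphisms of the closures. We normalize them to fix $0,1,\infty$. It is also shown there that the **gluing map** $(V^-)^{-1}V^+|_{\widehat{\mathbb R}}$ is quasisymmetric, and that every normalized quasisymmetric map arises in this way.

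**Corollary 3 (universal Thurston conjecture).** *For each $\kappa\in[-1,0)$, the gluing map determines $J$. Hence it defines a bijection from normalized quasicircles onto universal Teichmüller space.*

**Hyperbolic manifolds.** A hyperbolic manifold has *convex boundary* if it is locally isometric to bodies. No regularity is required.

**Theorem 4.** *(a) Let $M_1,M_2$ be compact connected hyperbolic 3-manifolds with nonempty convex boundary. A homeomorphism $M_1\to M_2$ that preserves lengths on the boundary is homotopic, relative to the boundary, to an isometry.*

*(b) Let $\Gamma$ be a finitely generated torsion-free Kleinian group, and let $\theta(\gamma)=w\gamma w^{-1}$ be a quasiconformal deformation of it. Assume that the convex hulls $K_1,K_2$ of the two limit sets are bodies. If there is a $\theta$-equivariant isometry $S_1\to S_2$, then $\theta$ is conjugation by an isometry of $\mathbb H^3$.*

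Part (a) covers smooth boundaries, all polyhedral metrics and three-dimensional convex cores at once. Part (b) extends the uniqueness in Thurston's conjecture to manifolds with cusps and degenerate ends.

**Rigidity without data at infinity.** A compact set in $\mathbb C$ is **NED** if deleting it from any rectangle does not change the extremal distance between opposite sides. By Ahlfors and Beurling [AB], these are exactly the sets whose complement admits only Möbius conformal embeddings. They are totally disconnected and have zero area. They include all sets of zero length, and some sets of Hausdorff dimension two.

**Theorem 5.** *If $\Lambda_1$ is NED, then every isometry from $S_1$ onto the boundary of a body is a congruence.*

For bodies, this weakens the zero-length hypothesis of [LLR] and removes all assumptions on $K_2$.

We prove no existence theorems. We also exclude two-dimensional convex sets, except in Corollary 3.

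### Method

He and Schramm [HS] prove rigidity of circle domains by fixing three points and counting fixed point indices. Two convex surfaces in general position have no fixed points to count. We count instead the points $p$ such that $f(p)$ lies on an outward normal at $p$, or $p$ lies on an outward normal at $f(p)$. Each is a fixed point of a contraction, so it has index $+1$, and there can be at most two. On the other hand, the six-dimensional isometry group lets us normalize at three points. The count is reminiscent of the Trushkina–Pak proof of infinitesimal rigidity of polytopes [Pa]. None of the rigidity theorems quoted above is used.

## 2. The nearest point retraction

Let $d$ be hyperbolic distance and $G=\mathrm{Isom}^+(\mathbb H^3)$. In the Klein model, $\overline K$ is a compact convex body with boundary $\Sigma$. Hence the projection $\rho$ to $\mathbb S^2$ along geodesic rays from an interior point of $K$ restricts to a homeomorphism $\Sigma\to\mathbb S^2$ fixing $\Lambda$. We use it to orient $\Sigma$. The surface $S$ is locally a Lipschitz graph, so its path metric induces its topology.

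A **normal ray** at $p\in S$ is an outward geodesic ray orthogonal to a support plane at $p$. The nearest point retraction $\pi:\overline{\mathbb B}\to\overline K$ is continuous [EM]. For $x\notin\overline K$ we have $\pi(x)\in S$, and $\pi(x)=p$ exactly when $x$ lies on a normal ray at $p$, ideal endpoint included.

**Lemma 6.** *If $x,y$ lie at distances $a,b\ge0$ along normal rays at $p,q\in S$, then*
$$\cosh d(x,y)-1\ \ge\ \cosh a\,\cosh b\,\big(\cosh d(p,q)-1\big).\tag{1}$$
*In particular, $\pi$ multiplies the length of a curve at distance at least $t>0$ from $K$ by at most $1/\cosh t$.*

*Proof.* Assume $\ell=d(p,q)>0$. In the hyperboloid model write $x=p\cosh a+n\sinh a$ and $y=q\cosh b+n'\sinh b$. Convexity gives $\langle n,q\rangle\le0$ and $\langle n',p\rangle\le0$.

Let $v,v'$ be the unit vectors at $p,q$ pointing into the segment $[p,q]$. Then $n=-\alpha v+n_\perp$ and $n'=-\beta v'+n'_\perp$, where $\alpha,\beta\ge0$ and $n_\perp,n'_\perp$ are orthogonal to both $p$ and $q$. Thus $\langle n,n'\rangle=-\alpha\beta\cosh\ell+\langle n_\perp,n'_\perp\rangle\le1$. Therefore
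$$\cosh d(x,y)\ge\cosh a\cosh b\cosh\ell-\sinh a\sinh b=\cosh(a-b)+\cosh a\cosh b\,(\cosh\ell-1).\qquad\square$$

**Lemma 7.** *Let $u:S\to\mathbb H^3$ be continuous and length-preserving. Suppose that $u(p)\notin K$ and $\pi u(p)=p$.*

*(a) The point $p$ is an isolated fixed point of $\pi u$, of index $+1$.*

*(b) Let $V$ be a neighbourhood of $p$. For all $g\in G$ close to the identity, there is $p'\in V$ with $gu(p')\notin K$ and $\pi gu(p')=p'$.*

*Proof.* Let $D_r$ be the closed intrinsic ball of radius $r$ about $p$. Choose $r,t>0$ so that $D_{3r}$ is a compact subset of $V$, and so that $gu(D_{3r})$ has distance at least $t$ from $K$ for all $g$ near the identity. Put $\mu=1/\cosh t<1$.

Almost shortest paths between points of $D_r$ stay in $D_{3r}$. So by Lemma 6, $\pi gu$ is $\mu$-Lipschitz on $D_r$ for the path metric. For $g$ close enough to the identity it moves $p$ by less than $(1-\mu)r$, and therefore maps $D_r$ into itself. Banach's theorem gives (b), and shows that $p$ is the only fixed point of $T=\pi u$ in $D_r$.

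Choose a compact subsurface $N\subset D_r$ with $D_{\mu r}\subset\operatorname{int}N$. Then $T(N)\subset\operatorname{int}N$, and a high iterate of $T$ maps $N$ into a disc contained in $N$. Hence $T$ acts nilpotently on the reduced homology of $N$, and its Lefschetz number is $1$. By the Lefschetz–Hopf theorem this is the index of $p$. $\square$

Call a closed set $A\subset\mathbb S^2$ **full** at $\xi\in A$ if $\operatorname{dist}(\zeta,A)=o(|\zeta-\xi|)$ as $\zeta\to\xi$ in $\mathbb S^2$. This holds at every Lebesgue density point. Fullness and conformality at a point may equally be read in a half-space model.

**Lemma 8.** *Suppose that $\Lambda$ is full at $\xi$. As $x\to\xi$ in $\overline{\mathbb B}\setminus\operatorname{int}K$,*
$$\pi(x)=x+o(|x-\xi|),\qquad \rho(x)=x+o(|x-\xi|).$$

*Proof.* Use the upper half-space with $\xi=0$ and $\infty\in\Lambda$. If $x\in\Lambda$ there is nothing to prove. Otherwise $x$, $\pi(x)$ and $\rho(x)$ all lie in the closure $H$ of the outer half-space of a support plane at $\pi(x)$.

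The ideal boundary of $H$ is a disc or half-plane. Its interior misses $\Lambda$, and it contains the vertical projection of $x$. If its radius is at least $\varepsilon|x|$, it contains a point $\zeta$ with $|\zeta|\le(1+\varepsilon)|x|$ and $\operatorname{dist}(\zeta,\Lambda)\ge\varepsilon|x|$. For fixed $\varepsilon$ and small $|x|$ this contradicts fullness. Hence $\operatorname{diam}H=o(|x|)$. $\square$

## 3. Counting normal points

In this section and the next, $f:\Sigma_1\to\Sigma_2$ is a homeomorphism that extends an isometry $S_1\to S_2$ and satisfies (C). After reflecting $K_2$ if necessary, $f$ preserves orientation.

The points of $\Lambda_1\setminus E$ where $\Lambda_1$ is not full form a set of zero area. Since $f$ is pointwise Lipschitz there, this set is a countable union of sets on which $f$ is Lipschitz. The graph over it is therefore $\mathcal H^2$-null, and we add it to $E$.

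Now let $\xi\in\Lambda_1\setminus E$, with approximating isometry $m$. Since $\Lambda_1$ is full at $\xi$, conformality implies that $\Lambda_2$ is full at $f(\xi)$. By Lemma 8, $\rho_2f\rho_1^{-1}$ agrees with $m$ to first order at $\xi$, so $m\in G$. If $f(\xi)=\xi$, we call $m'(\xi)\in\mathbb C\setminus\{0\}$ the **multiplier** of $\xi$.

A point $p\in S_1$ with $f(p)\ne p$ is called

- **outer** if $\pi_1f(p)=p$;
- **inner** if $\pi_2(p)=f(p)$, that is, if $f(p)$ is outer for $f^{-1}$;
- **normal** if it is outer or inner.

These terms apply equally to $gf:\Sigma_1\to g\Sigma_2$ for $g\in G$.

**Proposition 9.** *For every $g\in G$, the map $gf$ has at most two normal points.*

Call $f$ **generic** if:

1. either $\overline K_1\cap\overline K_2=\emptyset$, or the interiors of $K_1$ and $K_2$ meet;
2. $f$ has no fixed point in $S_1\cup E$;
3. no fixed point in $\Lambda_1\setminus E$ has multiplier $1$.

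**Lemma 10.** *A generic $f$ has at most two normal points.*

*Proof.* Suppose first that $\overline K_1\cap\overline K_2=\emptyset$. The outer points are then exactly the fixed points of $\pi_1f:\Sigma_1\to\Sigma_1$. This map factors through the contractible set $\overline K_2$, so its Lefschetz number is $1$. By Lemma 7 there is exactly one outer point. By symmetry there is exactly one inner point.

Now let $o$ be a common interior point, and let $\rho$ be radial projection from $o$. Put
$$Z=(\Sigma_1\setminus\operatorname{int}K_2)\cup(\Sigma_2\setminus\operatorname{int}K_1).$$
This is the boundary of $\overline K_1\cup\overline K_2$. Each closed ray from $o$ meets it exactly once, so $\rho:Z\to\mathbb S^2$ is a homeomorphism, which orients $Z$.

Sliding along rays deforms $Z$ onto $\Sigma_i$ inside $\overline{\mathbb B}\setminus\operatorname{int}K_i$, and $\pi_i$ retracts this set onto $\Sigma_i$. So $\pi_i:Z\to\Sigma_i$ has degree one. We obtain two maps of degree one,
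$$a=f\pi_1,\qquad b=\pi_2,\qquad a,b:Z\to\Sigma_2.$$

The index of an isolated solution of $a(x)=b(x)$ is the winding number of $b-a$ around it, in oriented charts. In dimension two this is symmetric in $a$ and $b$. If all solutions are isolated, the Lefschetz coincidence theorem [Br, VI.14] says that their indices sum to $\deg a+\deg b=2$. We show that every solution $x$ is isolated and has index $+1$.

*Case 1: $x\in\Sigma_2\setminus\overline K_1$.* Then $p=\pi_1(x)\in S_1$ and $f(p)=x$, so $p$ is outer. Near $x$ we have $Z=\Sigma_2$, $b=\mathrm{id}$ and $a=f(\pi_1f)f^{-1}$. Lemma 7(a) applies.

*Case 2: $x\in\Sigma_1\setminus\overline K_2$.* Then $f(x)=\pi_2(x)\in S_2$, so $x\in S_1$ is inner. Near $x$ we have $Z=\Sigma_1$. Precomposing with the orientation-preserving map $f^{-1}$ turns $(a,b)$ into $(\mathrm{id},\pi_2f^{-1})$. Lemma 7(a) applies to $K_2$ and $f^{-1}$.

*Case 3: $x\in\Sigma_1\cap\Sigma_2$.* Then $f(x)=x$. So $x\in\Lambda_1\setminus E$, with multiplier $c\ne1$, and both $\Lambda_i$ are full at $x$. Use half-space coordinates with $x=0$. For $y\in Z$ near $0$, put $z=\rho(y)\in\mathbb C$. Lemma 8 gives $\pi_i(y)=z+o(|z|)$ for $i=1,2$. Conformality and a second use of Lemma 8 give
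$$\rho b(y)-\rho a(y)=(1-c)z+o(|z|).$$
So $x$ is isolated and has index $+1$.

Hence there are exactly two solutions. An outer point $p$ gives the solution $x=f(p)$, and an inner point $p$ gives the solution $x=p$. In both cases $p=\pi_1(x)$, so distinct normal points give distinct solutions. $\square$

**Lemma 11.** *The set of $g\in G$ for which $gf$ is generic is dense.*

*Proof.* *Condition 1 holds on an open dense set.* Openness is clear. Suppose $x\in\overline K_1\cap g\overline K_2$. We show that an arbitrarily small change of $g$ makes the interiors meet. If $x\in\mathbb H^3$, move a nearby interior point of $gK_2$ onto a nearby interior point of $K_1$. If $x$ is ideal, put it at $0$ in the upper half-space. Rays from interior points of the two bodies to $0$ stay in the interiors, and contain points of equal height arbitrarily close to $0$. A small horizontal translation matches two such points.

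*Condition 2 holds outside a null set $\mathcal N\subset G$.* Let $X$ be $\mathbb H^3$ or $\mathbb S^2$, let $k=\dim X$, and suppose that $A\subset X\times X$ has $\mathcal H^k(A)=0$. The map $G\times X\to X\times X$, $(g,y)\mapsto(gy,y)$, is a submersion with fibres of dimension $6-k$. So the preimage of $A$ is $\mathcal H^6$-null, and so is its projection to $G$.

Apply this to the graphs of $f$ over $E$ and over $S_1$. The first is $\mathcal H^2$-null by (C). The second is locally a Lipschitz image of a planar disc, hence is $\mathcal H^3$-null.

*Condition 3.* Choose a coordinate with $\infty\notin\Lambda_1$, and let $\tau_v(z)=z+v$. By Fubini's theorem, almost every $g$ satisfies $\tau_vg\notin\mathcal N$ for almost every $v\in\mathbb C$. Fix such a $g$, and put $\psi(\zeta)=\zeta-gf(\zeta)$ for those $\zeta\in\Lambda_1$ where this is finite.

A fixed point of $\tau_vgf$ with multiplier $1$ is a solution of $\psi=v$ at which $\psi$ has derivative zero along $\Lambda_1$. For each $\varepsilon>0$, the bounded set where this derivative vanishes is an increasing union of sets on which $\psi$ is locally $\varepsilon$-Lipschitz. Its image therefore has area $O(\varepsilon^2)$, hence zero. So $\tau_vgf$ satisfies conditions 2 and 3 for almost every $v$.

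Thus conditions 2 and 3 hold together on a dense set. Intersecting it with the open dense set from condition 1 proves the lemma. $\square$

*Proof of Proposition 9.* By Lemma 7(b), applied to $gf$ and to its inverse, three distinct normal points would persist under every small change of $g$. This contradicts Lemmas 10 and 11. $\square$

**Corollary 12.** *If three distinct points of $S_1$ are each fixed or normal for $gf$, then at least two of them are fixed.*

*Proof.* Otherwise, by Proposition 9, two are normal and the third, $p$, is fixed. Compose $gf$ with a small translation along a normal ray of $K_1$ at $p$. Then $p$ becomes outer, while the other two normal points persist nearby. This contradicts Proposition 9. $\square$

## 4. Proof of Theorem 1

Write $s^\pm=\max(\pm s,0)$.

**Lemma 13.** *Let $p_1,p_2,p_3\in S_1$ be distinct. Let $\alpha_i$ and $\beta_i$ be unit-speed normal rays of $K_1$ at $p_i$ and of $K_2$ at $f(p_i)$. There are $s\in\mathbb R^3$ and $g\in G$ such that*
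$$g\beta_i(s_i^-)=\alpha_i(s_i^+),\qquad i=1,2,3.$$
*Thus $p_i$ is outer, fixed or inner for $gf$ according as $s_i>0$, $s_i=0$ or $s_i<0$.*

*Proof.* By (1) and the triangle inequality, $d(\alpha_i(a),\alpha_j(b))=a+b+O(1)$ for $i\neq j$, uniformly in $a,b\ge0$. The same holds for the $\beta_i$. Hence
$$\Psi_{ij}(s):=d\big(\alpha_i(s_i^+),\alpha_j(s_j^+)\big)-d\big(\beta_i(s_i^-),\beta_j(s_j^-)\big)=s_i+s_j+O(1).$$
The continuous map $(\Psi_{12},\Psi_{23},\Psi_{13})$ is thus a bounded perturbation of an invertible linear map of $\mathbb R^3$. By Brouwer's theorem it has a zero.

At that zero the two triples of points have the same mutual distances, so an isometry matches them. Composing with a reflection in a plane containing one triple, we may take this isometry in $G$. $\square$

*Proof of Theorem 1.* A congruence satisfies (C) with $E=\emptyset$. Conversely, assume (C). We claim that $d(f(p),f(q))=d(p,q)$ for all $p,q\in S_1$.

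Suppose not. Corollary 12 and Lemma 13 are symmetric in $f$ and $f^{-1}$. So we may assume that there are disjoint nonempty open sets $V,V'\subset S_1$ with
$$d(p,q)<d(f(p),f(q))\qquad(p\in V,\ q\in V').\tag{2}$$

Fix $q\in V'$ and a normal ray $\alpha$ at $q$. For distinct $p,p'\in V$, apply Lemma 13 to $p,p',q$, using the ray $\alpha$. By Corollary 12, two of these points are fixed by $gf$. By (2), they are $p$ and $p'$, and $q$ is not fixed. Nor is $q$ inner, since the retraction onto $gK_2$ would then give $d(gf(p),gf(q))\le d(p,q)$. Hence $gf(q)=\alpha(s)$ with $s>0$, and
$$d(p,p')=d(f(p),f(p')),\qquad d(p,\alpha(s))=d(f(p),f(q)),\qquad d(p',\alpha(s))=d(f(p'),f(q)).$$

The first equality shows that $f|_V$ preserves $d$. Now keep $p$ fixed and let $p'$ vary. Since $d(p,\alpha(s))$ is strictly increasing in $s$, the second equality shows that $s$ does not depend on $p'$. By the third, the map on $f(V)\cup\{f(q)\}$ that equals $f^{-1}$ on $f(V)$ and sends $f(q)$ to $\alpha(s)$ preserves distances. It therefore extends to an isometry $k$ of $\mathbb H^3$, and
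$$kf|_V=\mathrm{id},\qquad kf(q)\notin K_1,\qquad \pi_1kf(q)=q.$$

Since $V$ is not contained in a geodesic, at most two isometries $k$ satisfy the first condition. For each of them, Lemma 7(a) shows that the points $q$ satisfying the other two conditions form a discrete set, which is countable. But $q$ was an arbitrary point of the uncountable set $V'$. This contradiction proves the claim.

So $f|_{S_1}$ is the restriction of an isometry $k$ of $\mathbb H^3$, and the bodies $kK_1$ and $K_2$ have the same boundary $S_2$. Their interiors are components of $\mathbb H^3\setminus S_2$. If these components differ, a plane separates them, and it contains $S_2$. The bodies are then opposite half-spaces, and we compose $k$ with the reflection in that plane. $\square$

## 5. Hyperbolic manifolds

**Proposition 14.** *Suppose that $\Lambda_1$ and $\Lambda_2$ have zero area. If an isometry $f:S_1\to S_2$ is the restriction of a quasi-isometric embedding $K_1\to\mathbb H^3$, then $f$ is a congruence.*

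*Proof.* A quasi-isometric embedding of geodesic Gromov hyperbolic spaces extends continuously at infinity, and the boundary map is a quasisymmetric embedding [BS, §5.2]. Since $S_i$ is dense in $\Sigma_i$, it follows that $f$ extends to a homeomorphism $\Sigma_1\to\Sigma_2$. Moreover, there is a constant $L$ such that, for points of $\Lambda_1$,
$$|\xi'-\xi|\le|\xi''-\xi|\ \Longrightarrow\ |f(\xi')-f(\xi)|\le L\,|f(\xi'')-f(\xi)|.$$

Take a maximal $\delta$-separated set $\{\xi_j\}\subset\Lambda_1$, and put
$$r_j=\sup\{|f(\xi)-f(\xi_j)|:\xi\in\Lambda_1,\ |\xi-\xi_j|\le\delta\}.$$
Then $r_j\le L|f(\xi_l)-f(\xi_j)|$ for $l\ne j$. So the open discs of radii $r_j/2L$ about the points $f(\xi_j)$ are disjoint. So are the open discs of radius $\delta/2$ about the points $\xi_j$.

As $\delta\to0$, these two families lie in shrinking neighbourhoods of the null sets $\Lambda_2$ and $\Lambda_1$. Hence $\sum_j(\delta^2+r_j^2)\to0$. Thus (C) holds with $E=\Lambda_1$, and Theorem 1 applies. $\square$

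An isometry of $\mathbb H^3$ that preserves a body and fixes its boundary pointwise is the identity. Consequently, if $f$ is equivariant for groups preserving $K_1$ and $K_2$, then so is the ambient isometry extending it.

*Proof of Theorem 4(a).* The universal cover of $M_i$ is isometric to a body $K_i$ [CEG, §I.1.4], on which the deck group acts cocompactly. So $\Lambda_i$ is the limit set of a convex cocompact group, and it is not all of $\mathbb S^2$. By Ahlfors' theorem it has zero area.

The homeomorphism lifts to a quasi-isometry $K_1\to K_2$ by the Milnor–Švarc lemma. Proposition 14 gives an equivariant isometry $K_1\to K_2$ that agrees with the lift on $S_1$. The geodesic homotopy between the two maps is equivariant and constant on $S_1$, so it descends to the required homotopy. $\square$

*Proof of Theorem 4(b).* We use three known facts.

- The limit set of a finitely generated Kleinian group is $\mathbb S^2$ or has zero area [Ag, CG, Ca].
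- The quotient $S_1/\Gamma$ is a complete hyperbolic surface of finite area, and its cusps represent parabolic elements of $\Gamma$. This follows from the Ahlfors finiteness theorem and Thurston's description of the convex core; see [EM].
- The map $w$ extends to a $\theta$-equivariant bi-Lipschitz homeomorphism $W$ of $\mathbb H^3$ [Mc].

Let $f$ be the equivariant isometry. By Proposition 14 it suffices to show that the continuous $\Gamma$-invariant function $d(f(p),W(p))$ is bounded on $S_1$. For this it suffices to bound it along a lift $c(s)$, $s\ge0$, of one unit-speed ray in each cusp.

Let $\gamma$ be the corresponding parabolic. Choose half-space coordinates in which $\gamma$ and $\theta(\gamma)$ are both $z\mapsto z+1$, and $w(0)=0$. Since $d(c(s),\gamma c(s))=O(e^{-s})$, the height of $c(s)$ is at least a constant times $e^s$. Since $c$ has unit speed, its height and its horizontal coordinate are $O(e^s)$. So $c(s)$ stays a bounded distance from $(0,e^s)$. The same argument applies to $f(c(s))$.

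Finally, $w$ fixes $\infty$ and every integer $n$. Quasi-isometries coarsely preserve centres of ideal triangles. Applied to the triangles with vertices $0,n,\infty$, this shows that $W$ moves the points $(0,t)$, $t\ge1$, a bounded distance. Hence $d(f(c(s)),W(c(s)))$ is bounded. $\square$

## 6. The Weyl problem and quasicircles

**Lemma 15.** *Let $F_1,F_2$ be homeomorphisms of $\mathbb S^2$ of class $W^{1,2}$. Then $(F_1,F_2)$ maps sets of zero area to $\mathcal H^2$-null sets.*

*Proof.* This is the classical length–area argument. Let $B$ be a small disc. By Fubini's theorem and the Cauchy–Schwarz inequality, some concentric circle in $2B\setminus B$ has an $F_i$-image of squared length at most $C\int_{2B}|DF_i|^2$. Since $F_i$ is a homeomorphism,
$$(\operatorname{diam}F_i(B))^2\le C\int_{2B}|DF_i|^2.$$

Enclose the given null set in an open set $O$ of small area. Cover $O$ by Whitney discs $B$ whose doubles lie in $O$ and have bounded overlap. The squared diameters of the sets $(F_1,F_2)(B)$ then sum to at most $C\int_O(|DF_1|^2+|DF_2|^2)$, which can be made arbitrarily small. $\square$

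*Proof of Theorem 2.* Move the bodies so that both contain the origin in their interiors, and let $\rho(x)=x/|x|$. Put $A=\widehat{\mathbb C}\setminus U$, $F_i=\rho\varphi_i$ and $f=\varphi_2\varphi_1^{-1}$.

The $F_i$ are $W^{1,2}$ homeomorphisms, so they are differentiable almost everywhere by the Gehring–Lehto theorem [LV]. Since $F_i=\varphi_i$ on $A$, their derivatives agree almost everywhere on $A$. Hence, at almost every $z\in A$, the set $A$ is full and both $F_i$ have nonzero conformal differentials.

Fix such a $z$ and put $\xi_i=F_i(z)$. Then $\Lambda_i=F_i(A)$ is full at $\xi_i$. Choose an isometry $m$ of $\mathbb H^3$ whose boundary map agrees with $F_2F_1^{-1}$ to first order at $\xi_1$. We have $\rho f=F_2F_1^{-1}\rho$ on $\Sigma_1$. Lemma 8, applied to both bodies, now gives $f(x)=m(x)+o(|x-\xi_1|)$. So $f$ is conformal at $\xi_1$.

The graph of $f$ over the remaining points of $\Lambda_1$ is the image of a null set under $(F_1,F_2)$. By Lemma 15, condition (C) holds, and Theorem 1 gives the first assertion.

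Now let $\varphi$ be any realization. On $U$, the function $\tfrac12\lambda(1-|\varphi|^2)$ is an upper gradient for $\varphi$ as a map to $\mathbb R^3$. Since $\lambda^2dx\,dy$ is the area measure of $h$, the square integral of this function is the Euclidean area of $S$. That area is at most $16\pi$ for every convex surface in the Poincaré ball [LW, Theorem 4.1]. On $\widehat{\mathbb C}\setminus\overline U$, the map $\varphi$ is a conformal injection into $\mathbb S^2$, so it has finite energy there too. If $\partial U$ is removable, then $\varphi\in W^{1,2}(\widehat{\mathbb C})$ and $\partial U$ has zero area. Hence $\varphi$ is regular. $\square$

*Proof of Corollary 3.* Let $J_1,J_2$ have the same gluing map $\chi$. Assume first that both associated convex sets are bodies. By conformal welding [LV], there are conformal maps $u^\pm$ from the half-planes onto the two sides of a quasicircle $J_0$, with $(u^-)^{-1}u^+=\chi$ on $\widehat{\mathbb R}$.

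Let $U=\widehat{\mathbb C}\setminus J_0$, with its complete conformal metric of curvature $\kappa$. The maps $V_i^\pm(u^\pm)^{-1}$ agree on $J_0$, so they define a realization $\varphi_i$. Quasicircles are removable, so by Theorem 2 the map $\varphi_2\varphi_1^{-1}$ is the restriction of an isometry of $\mathbb H^3$. This isometry preserves orientation and fixes $0,1,\infty$. It is therefore the identity, and $J_1=J_2$.

It remains to treat the case where $\kappa=-1$ and, say, $J_2$ is round. Then $J_2=\widehat{\mathbb R}$ and $\chi=\mathrm{id}$. Suppose that $J_1$ is not round. Complex conjugation induces, through $V_1^\pm$, an isometry of $S_1$ that exchanges its two components and extends by the identity on $J_1$. Since $J_1$ has zero area, (C) holds with $E=J_1$. Theorem 1 then yields a nontrivial isometry of $\mathbb H^3$ fixing the non-round curve $J_1$ pointwise, which is impossible.

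Surjectivity is Theorems A and B of [BDMS]. $\square$

## 7. NED ideal boundaries

Here $f:S_1\to S_2$ is an arbitrary isometry, and no extension is assumed. Move both bodies so that they contain the origin in their interiors. Let $\rho_i:\Sigma_i\to\mathbb S^2$ be the radial homeomorphisms, and put $\Omega_i=\mathbb S^2\setminus\Lambda_i$.

**Lemma 16.** *The map $F=\rho_2f\pi_1:\Omega_1\to\Omega_2$ is locally Lipschitz, and $\int_{\Omega_1}|DF|^2<\infty$, where $|DF|$ is the pointwise Lipschitz constant.*

*Proof.* Let $P(x,\zeta)=(1-|x|^2)/|x-\zeta|^2$ be the density of the visual metric from $x$, so that $\int_{\mathbb S^2}P(x,\cdot)^2=4\pi$. Letting $a=b\to\infty$ in (1) gives
$$4\sinh^2\tfrac12d(\pi_1\zeta,\pi_1\zeta')\le P(\pi_1\zeta,\zeta)\,P(\pi_1\zeta',\zeta')\,|\zeta-\zeta'|^2 .$$
Radial projection has derivative of norm $1/\sinh d(0,y)$ at $y$, and $f$ preserves lengths. So $F$ is locally Lipschitz, with
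$$|DF(\zeta)|\le Ce^{-d(0,f\pi_1\zeta)}P(\pi_1\zeta,\zeta).$$

Take a maximal intrinsically $1$-separated set $\{p_j\}\subset S_1$, and put $q_j=f(p_j)$. When $\pi_1\zeta$ is within intrinsic distance $1$ of $p_j$, the bound above is at most $C'e^{-d(0,q_j)}P(p_j,\zeta)$. So it suffices to show that $\sum_je^{-2d(0,q_j)}<\infty$.

Let $y_j$ lie at distance $1$ along a normal ray at $q_j$, and let $B_j$ be the open hyperbolic ball of radius $\frac12$ about $y_j$. These balls are disjoint. Indeed, a segment $[y_j,y_l]$ of length less than $1$ would project to a path in $S_2$ of length less than $1$.

The balls lie in the region $\frac12\le d(\cdot,K_2)\le\frac32$. Each ray from the origin meets this region in a set of uniformly bounded diameter. To see this, let $x$ be its first point in the region, and consider the support plane at $\pi_2(x)$ orthogonal to $[\pi_2(x),x]$. Along the ray, the hyperbolic sine $v$ of the signed distance to this plane satisfies $v''=v$. It is negative at the origin and positive at $x$, hence increasing. So at distance $t$ beyond $x$ we have $v\ge\sinh(\frac12)\cosh t$, which exceeds $\sinh(\frac32)$ after a bounded time.

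Thus each ray meets boundedly many $B_j$. Since $B_j$ subtends a solid angle of at least a constant times $e^{-2d(0,q_j)}$, the sum converges. $\square$

*Proof of Theorem 5.* Choose a coordinate with $\Lambda_1\subset\mathbb C$. Write $F=\Phi\sigma$, where $\Phi=\rho_2f\rho_1^{-1}:\Omega_1\to\Omega_2$ is a homeomorphism of connected open sets, and $\sigma=\rho_1\pi_1|_{\mathbb S^2}$.

Define $\sigma_\varepsilon$ in the same way as $\sigma$, using the closed $\varepsilon$-neighbourhood of $K_1$. That body has a unique normal ray at each boundary point. So $\sigma_\varepsilon$ is a homeomorphism of $\mathbb S^2$ fixing $\Lambda_1$ pointwise, and $\sigma_\varepsilon\to\sigma$ uniformly.

For a square $Q$ of small side $\delta$ that meets $\Lambda_1$, put
$$e(Q)^2=\int_{5Q\setminus\Lambda_1}(1+|DF|)^2.$$
By Lemma 16, $e(Q)\to0$ uniformly as $\delta\to0$.

Surround $Q$ by four $5\delta\times\delta$ rectangles in $5Q$, arranged like the sign $\#$. By the NED property, each contains a curve that joins its short sides, avoids $\Lambda_1$, and has an $F$-image of length at most $Ce(Q)$. Trim these curves and perturb them to be polygonal. Their union then contains a Jordan curve $J\subset\Omega_1$ surrounding $Q$, with $\operatorname{diam}F(J)\le Ce(Q)$.

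Let $D$ be the image of the inside of $J$ under $\sigma_\varepsilon$. For small $\varepsilon$, it is a small Jordan domain containing $Q\cap\Lambda_1$, and $\operatorname{diam}\Phi(\partial D)\le Ce(Q)$. The two components of $\Omega_1\setminus\partial D$ are mapped to opposite sides of the Jordan curve $\Phi(\partial D)$. The outer component contains a disc independent of $Q$. So for small $\delta$ the inner component goes to the small side, and
$$\operatorname{diam}\Phi(D\setminus\Lambda_1)\le Ce(Q).\tag{3}$$

Since $\Lambda_1$ is nowhere dense, (3) shows that $\Phi$ extends continuously to $\mathbb S^2$. The extension maps $\Lambda_1$ into $\Lambda_2$. It is injective, because any two points of $\Lambda_1$ are separated by such a curve $\partial D$, and their images lie on opposite sides of $\Phi(\partial D)$. So it is a homeomorphism, and $\rho_2^{-1}\Phi\rho_1:\Sigma_1\to\Sigma_2$ extends $f$.

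Finally, sum over the squares of a $\delta$-grid that meet $\Lambda_1$. Since $\Lambda_1$ has zero area, $\delta\le e(Q)$. Together with (3) this gives
$$\sum_Q\Big(\delta^2+\big(\operatorname{diam}f(Q\cap\Lambda_1)\big)^2\Big)\le C\int_{0<\operatorname{dist}(\cdot,\Lambda_1)<10\delta}(1+|DF|)^2\longrightarrow0 .$$
So (C) holds with $E=\Lambda_1$, and Theorem 1 applies. $\square$
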